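# Sharp $L^p$ Estimates for Fourier Transforms of Hypersurface Measures in All Dimensions and PDE Applications

Claude

*Autonomous unpublished manuscript*

## 1. Background and Theorem Statements

Consider a smooth hypersurface in $\mathbb R^{n+1}$, written locally as the graph of a real-valued function $S$ on an open set $U\subset\mathbb R^n$. Apart from signs, the Fourier transform of a smooth compactly supported density on it is

$$T(\lambda,\mu)=\int_{\mathbb R^n}e^{i\lambda S(x)+i\mu\cdot x}\phi(x)\,dx,\qquad \phi\in C_c^\infty(U).\tag{1.1}$$

We write $H_f=\det\nabla^2f$ and $H=H_S$. Thus $H$ is the Gaussian curvature times a smooth nonvanishing factor.

Much of the work on (1.1) concerns its supremum over $\mu$. For $n=2$ this is well understood through [K], [IKeM] and [IM]. In higher dimensions sharp results are available for special classes, such as convex hypersurfaces [BNW] and hypersurfaces in $\mathbb R^4$ with vanishing curvature [IT].

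For applications to PDE one also needs to know on how large a set of $\mu$ the function $T$ is large. Greenblatt [G1] proved that $|T(\lambda,\mu)|\le C|\mu|^{-1/2}$ for real-analytic $S$ when $n=2$. He deduced $L^p$ to $L^q$ estimates from Young's inequality, and pointed out that their exponents were not meant to be optimal. The quantity that enters such arguments is an $L^p$ norm of $T(\lambda,\cdot)$, which is the subject of this paper.

Stationary phase predicts that $|T|$ is about $\lambda^{-n/2}|H(x)|^{-1/2}$ at $\mu=-\lambda\nabla S(x)$. Changing variables from $\mu$ to $x$ then suggests

$$\int|T(\lambda,\mu)|^p\,d\mu\approx\lambda^{-n(p/2-1)}\int|\phi|^p|H|^{1-p/2}\,dx.\tag{1.2}$$

For $p=2$ this is Plancherel's theorem. For convex hypersurfaces of finite type, Svensson [Sv], building on Randol [R], proved the predicted pointwise upper bound, and the upper bound in (1.2) follows.

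Without convexity the pointwise bound is false. It already fails on the shadow side of a fold, where there is no critical point. Damping by $|H|^{1/2}$ does not in general restore the decay $\lambda^{-n/2}$ either; see [CDMM] and [Gr]. Averages and maximal functions in the nonconvex case were studied in [M] and [I]. For surfaces in $\mathbb R^3$ whose curvature vanishes along a curve in a nondegenerate way, Erdős and Salmhofer [ESa] showed that $T\in L^p(\mathbb R^3)$ for $p>4$. Related results in $\mathbb R^3$ are in [CSc] and [G2].

We prove the upper bound in (1.2), up to an arbitrarily small power of $\lambda$, for every smooth hypersurface in every dimension when $2<p\le 2n/(n-1)$. It comes from an inequality that is uniform over all semialgebraic phases and amplitudes.

Call $p$ *admissible* if $2<p<\infty$ and $(n-1)p\le2n$. A semialgebraic set has *complexity at most $D$* if it is a Boolean combination of at most $D$ polynomial inequalities of degree at most $D$. The complexity of a real or complex function is that of its graph. For a semialgebraic $f$, the function $H_f$ is defined almost everywhere. For $R\ge2$ put

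$$I_R(a,f)=\bigg(\int_{[-R,R]^n}\ \sup_{1\le r\le2}\Big|\int a(x)e^{ir(f(x)+\mu\cdot x)}\,dx\Big|^p\,d\mu\bigg)^{1/p}.\tag{1.3}$$

**Theorem 1.1.** Let $p$ be admissible and let $D,N,\epsilon>0$. There is a constant $C=C(n,p,D,N,\epsilon)$ with the following property. Suppose $a$ and $f$ are semialgebraic functions on $\mathbb R^n$ of complexity at most $D$, with $f$ real-valued, $|a|\le1$, and $a=0$ off $[-R,R]^n$. Then

$$I_R(a,f)^p\le CR^\epsilon\int|a|^p|H_f|^{1-p/2}\,dx+CR^{-N}.\tag{1.4}$$

If $n\ge2$, this is false for every $p>2n/(n-1)$.

No bound on $f$ or its coefficients is assumed, and $a$ may be discontinuous. Apart from the terms involving $R$, the inequality is affine invariant. For smooth hypersurfaces it has the following consequence.

**Theorem 1.2.** Let $S$ be smooth, let $k_1(x),\dots,k_n(x)$ be the eigenvalues of $\nabla^2S(x)$, and let $p$ be admissible. For all $\epsilon,N>0$ and $\lambda\ge2$,

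$$\int|T(\lambda,\mu)|^p\,d\mu\le C\lambda^\epsilon\int|\phi|^p\prod_{j=1}^n(1+\lambda|k_j|)^{1-p/2}\,dx+C\lambda^{-N}.\tag{1.5}$$

In the real-analytic case the factor $\lambda^\epsilon$ can be removed, and one gets a necessary and sufficient condition. Randol's maximal function, in graph coordinates, is

$$T^*(v)=\sup_{\lambda\ge1}\lambda^{n/2}|T(\lambda,-\lambda v)|.$$

**Theorem 1.3.** Let $S$ be real-analytic and let $p$ be admissible. The following are equivalent.

a) $|H|^{1-p/2}$ is locally integrable on $U$.

b) For each $\phi$ there is a $C$ such that $\|T(\lambda,\cdot)\|_p\le C\lambda^{-n(1/2-1/p)}$ for $\lambda\ge1$.

c) For each $\phi$, the function $T^*$ is in $L^p(\mathbb R^n)$.

This is a nonconvex version of Svensson's theorem. In contrast to the convex case, some upper bound on $p$ is needed. In Section 4 we give, for $n\ge5$, an example where a) holds and b) fails for $p$ slightly larger than $2+8/(3n-8)$.

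We turn to integrability on $\mathbb R^{n+1}$. Let $p_0=2(n+1)/n$. If $H$ does not vanish, then $T\in L^p(\mathbb R^{n+1})$ for all $p>p_0$. For no $S$ and no nonzero $\phi$ is $T$ in $L^{p_0}$. The next theorem says exactly when the best possible range holds.

**Theorem 1.4.** Let $S$ be smooth.

a) One has $T\in L^p(\mathbb R^{n+1})$ for all $p>p_0$ and all $\phi$ if and only if $|H|^{-\gamma}$ is locally integrable on $U$ for all $\gamma<1/n$.

b) If $\phi$ is replaced by $\phi|H|^{1/(2n+2)}$, then $T\in L^p(\mathbb R^{n+1})$ for all $p>p_0$ and every $S$. No smaller power of $|H|$ has this property.

For example, the condition in a) holds whenever the curvature vanishes to order at most $n$ at each point. When $n=2$, this lowers the exponent $4$ of [ESa] to the optimal value $3$.

The uniformity in Theorem 1.1 also allows the density to oscillate.

**Theorem 1.5.** Let $S$ be smooth and let $Q_0\subset U$ be compact. Let $g=ae^{if}$, where $a$ and $f$ are semialgebraic of complexity at most $D$, $f$ is real-valued, and $a\in L^{p_0}$ vanishes off $Q_0$. Then for $R\ge2$ and $\epsilon>0$,

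$$\int_{[-R,R]^{n+1}}\Big|\int e^{i\lambda S(x)+i\mu\cdot x}g(x)\,dx\Big|^{p_0}d\lambda\,d\mu\le CR^\epsilon\int|g|^{p_0}(|H|+R^{-n})^{-1/n}\,dx.\tag{1.6}$$

The constant depends only on $S$, $Q_0$, $D$ and $\epsilon$.

For arbitrary $g$, (1.6) is the local endpoint form of the restriction conjecture with affine surface measure; see [S] and [CZ] for background. That conjecture is open in high dimensions even for the paraboloid, and we do not prove it. Theorem 1.5 shows that it has no counterexample among semialgebraic data of bounded complexity, in any dimension and on any smooth hypersurface. This class contains the Knapp examples and all polynomial chirps of bounded degree. The theorem is an oscillatory counterpart of the Kakeya bound of Katz and Rogers [KR] for semialgebraic sets.

### PDE applications

Let $B\subset\mathbb R^n$ be a ball and let $S$ be real-analytic near $\overline B$. Let $S(-i\partial)$ be the Fourier multiplier with symbol $S$. For $\hat g\in C_c^\infty(B)$, consider

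$$\partial_tu=iS(-i\partial)u,\qquad u(0,\cdot)=g.\tag{1.7}$$

**Theorem 1.6.** Suppose $q_0$ is admissible and $|H|^{1-q_0/2}$ is integrable near $\overline B$. If $(1/p,1/q)$ lies in the closed triangle with vertices $(1/2,1/2)$, $(1,1/2)$ and $(1,1/q_0)$, then

$$\|u(t,\cdot)\|_q\le C(1+|t|)^{-n(1/2-1/q)}\|g\|_p.\tag{1.8}$$

No nonzero $g$ gives faster decay. Conversely, if (1.8) holds for $(p,q)=(1,q_0)$, then $|H|^{1-q_0/2}$ is locally integrable on $B$.

The rate in (1.8) is that of the Schrödinger equation. The hypothesis holds for some $q_0>2$ whenever $H$ is not identically zero. For $n=2$ the theorem gives exponents $q\le4$, which complements the range $1/p-1/q\ge3/4$ of [G1].

The proof of Theorem 1.1 integrates out one variable at a time. Several of its ingredients come from earlier work:

- The use of piecewise monotonicity in oscillatory integrals follows [PSS] and [BGZZ].
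- The derivative bounds in Lemma 2.3 are of the kind introduced by Yomdin [Y].
- The passage from polynomials to smooth functions is as in [LY].
- A determinant that is polynomial in the time variable is also central to [KR].

What is new is the inequality (1.4), which is stable under partial Fourier transforms, and the treatment of short intervals through the identity (3.7).

## 2. A Decomposition in One Variable

Call a set or function *tame* if it is semialgebraic with complexity bounded in terms of $n,p,D,N,\epsilon$ alone. The bound may not depend on $R$ or on other real parameters in its definition. Constants $C$ have the same dependence. An error is *negligible* if it is $O(R^{-M})$, where $M$ can be made as large as we wish by choosing auxiliary constants, such as orders of differentiability. We may assume that $R$ is large.

We use three standard facts, for which see [vdD].

1. Anything defined from tame objects by a first-order formula is tame. This includes sums, products, derivatives where they exist, and unique solutions of tame equations.
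2. For each fixed $k$, a tame function is $C^k$ off a closed tame null set. The boundary of a tame set is a null set.
3. Write $x=(z,y)\in\mathbb R^{n-1}\times\mathbb R$. Suppose we are given a bounded tame set $\Omega$, finitely many real tame functions, and an integer $k$. Apart from finitely many points, each fiber $\Omega_z$ is a union of at most $C$ disjoint open intervals $(\alpha(z),\beta(z))$ with tame endpoints. On each interval the functions are $C^k$ in $y$, and their $y$-derivatives of orders $0,\dots,k$ are monotone.

The quantity $I_R(a,f)$ is subadditive in $a$, and

$$I_R(a,f)\le(2R)^{n/p}\|a\|_1.\tag{2.1}$$

In dimension zero we set $I_R(a,f)=|a|$ and $H_f=1$, so that Theorem 1.1 is trivial there.

The first lemma lets us change the phase by a function that is not too large.

**Lemma 2.1.** Suppose (1.4) holds in dimension $m$. Let $a,f$ be as in Theorem 1.1 in that dimension, and fix $\eta>0$. Let $h_1,\dots,h_J$ be boundedly many real tame functions with $|h_j|\le R^\eta$ wherever $a\ne0$. Then

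$$I_R(a,f)^p\le CR^{3p\eta}\int|a|^p\big(\max_j|H_{f+h_j}|\big)^{1-p/2}\,dx+CR^{-N}.$$

**Proof.** By splitting the domain according to which $j$ attains the maximum, we may assume there is a single function $h$. Split the domain further into $O(R^{2\eta})$ tame sets, on each of which $|h-t|\le R^{-\eta}$ for some constant $t$. On such a set,

$$e^{irf}=e^{-irt}\sum_{l<L}\frac{(-ir)^l}{l!}(h-t)^l\,e^{ir(f+h)}+O(R^{-L\eta}).$$

For large $L$ the remainder contributes a negligible error. The restrictions of $a(h-t)^l$ to the set are tame and bounded by $|a|$. Apply (1.4) to each of them, with phase $f+h$ and $\epsilon=\eta$, and add the results. ∎

**Lemma 2.2.** Let $P$ be a polynomial of degree at most $m$, and let $\gamma>0$ satisfy $\gamma m<1$. Then for all $s_0$ and $L>0$,

$$\int_{s_0-L}^{s_0+L}|P(s)|^{-\gamma}\,ds\le C_{m,\gamma}L\,|P(s_0)|^{-\gamma}.$$

**Proof.** Normalize so that $s_0=0$, $L=1$ and $P(s)=\prod(1-s/\zeta_j)$. By Hölder's inequality it suffices to bound $\int_{-1}^1|1-s/\zeta|^{-\gamma m}ds$ uniformly in $\zeta$. The integrand is at most $2$ if $|\zeta|\ge2$, and at most $2|s-\zeta|^{-\gamma m}$ otherwise. ∎

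**Lemma 2.3.** Let $\Omega\subset[-R,R]^n$, $a$ and $f$ be tame, with $|a|\le1_\Omega$ and $f$ of class $C^3$ near each point of $\Omega$. Fix $k$. Then $a$ is the sum of a function $a_0$ with $I_R(a_0,f)$ negligible and $O(\log^2R)$ tame functions $b$. To each $b$ there correspond numbers $A>0$ and $0<d\le R$, a tame set $\Omega'\subset[-R,R]^{n-1}$, and a tame function $c(z)$, such that the following hold.

a) $b(z,y)=0$ unless $z\in\Omega'$ and $|y-c(z)|\le d$.

b) For $z\in\Omega'$, the interval $Y_z=[c(z)-4d,c(z)+4d]$ lies in $\Omega_z$. On $Y_z$ one has $|f_{yy}|\le A$, and

$$|\partial_y^jb|\le Cd^{-j},\qquad|\partial_y^{j+2}f|\le CAd^{-j}\qquad(0\le j\le k).$$

c) Either $Ad^2\le1$, or $|f_{yy}|\ge A/2$ on every $Y_z$.

**Proof.** Let $M$ be large. Consider first the part of $\Omega$ where $|f_{yy}|>R^M$. By fact 3 and van der Corput's lemma [S], the $y$-integral in (1.3) over this part is $O(R^{-M/2})$, which is negligible.

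Divide the rest into the set $\{|f_{yy}|\le R^{-2}\}$, for which we take $A=R^{-2}$, and $O(\log R)$ sets $\{A/2<|f_{yy}|\le A\}$. Part c) will then hold because $d\le R$.

Apply fact 3 to one of these sets and to $\operatorname{Re}a$, $\operatorname{Im}a$ and $f$, with order $k+2$. Fix one of the resulting intervals $(\alpha,\beta)$. If $F'$ is monotone on $[y-\rho,y+\rho]$, the mean value theorem gives $|F'(y)|\le2\rho^{-1}\sup|F|$. Iterating, at distance $\rho$ from the endpoints we have

$$|\partial_y^ja|\le C\rho^{-j},\qquad|\partial_y^{j+2}f|\le CA\rho^{-j}\qquad(0\le j\le k).\tag{2.2}$$

Choose a piecewise polynomial $C^k$ function $\psi$ with $0\le\psi\le1$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For dyadic $\rho$, put

$$u_\rho=\psi((y-\alpha)/\rho),\qquad v_\rho=\psi((\beta-y)/\rho).$$

The product $u_\rho v_\rho$ vanishes if $\rho\ge R$. If $\rho\le R^{-M}$, it equals $1$ on $(\alpha,\beta)$ outside a set of length $4R^{-M}$, and that set contributes a negligible error by (2.1). We are left with $O(\log R)$ differences

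$$u_\rho v_\rho-u_{2\rho}v_{2\rho}=(u_\rho-u_{2\rho})v_\rho+u_{2\rho}(v_\rho-v_{2\rho}).$$

The first term is supported where $\rho\le y-\alpha\le4\rho$ and $\beta-y\ge\rho$. Let $d=\rho/8$ and $\omega(t)=\psi(t+2)-\psi(t+1)$. The integer translates of $\omega$ sum to $1$, and $\omega$ is supported in $[-1,1]$. For $8\le l\le32$, set $c=\alpha+ld$ and

$$b=a\,(u_\rho-u_{2\rho})v_\rho\,\omega((y-c)/d).$$

Let $\Omega'$ be the set of $z$ for which the interval exists and $\beta-c\ge7d$. Then a) holds. The interval $Y_z$ is at distance at least $3d$ from $\alpha$ and $\beta$, so b) follows from (2.2). The second term is treated symmetrically, with $c=\beta-ld$. ∎

## 3. Proof of Theorem 1.1

We use induction on $n$. An exponent that is admissible for $n$ is admissible for $n-1$, so Lemma 2.1 is available in $n-1$ variables.

It is enough to prove the following statement for each fixed $M$. Suppose $\Omega\subset[-R,R]^n$ is tame, $f$ is $C^3$ near each point of $\Omega$, and $|H_f|\ge\kappa$ on $\Omega$, where $R^{-M}\le\kappa\le R^M$. If $a$ is tame and $|a|\le1_\Omega$, then

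$$I_R(a,f)^p\le CR^\epsilon|\Omega|\kappa^{1-p/2}+CR^{-N}.\tag{3.1}$$

To deduce (1.4), discard the null set where $f$ is not $C^3$, and take $M$ large. The remaining domain is handled in four parts.

- The part where $|a|\le R^{-M}$ is negligible by (2.1).
- On the part where $|H_f|\le R^{-M}$, (2.1) and Hölder's inequality give $I_R(a,f)\le(2R)^n\|a\|_p$, which is stronger than (1.4).
- The part where $|H_f|\ge R^M$ is negligible by (3.1) with $\kappa=R^M$.
- What is left splits into $O(\log^2R)$ sets on which $|a|$ and $|H_f|$ vary by at most a factor of $2$, and (3.1) applies to each.

We may also assume that

$$(n-1)(p/2-1)<1.\tag{3.2}$$

Indeed, the inner integral in (1.3) is at most $(2R)^n$. So (3.1) for an exponent $p_1<p$ implies (3.1) for $p$, with $\epsilon$ increased by $(n+M)(p-p_1)$. This covers the endpoint $p=2n/(n-1)$.

Fix a small $\eta>0$, then a large $k$, and apply Lemma 2.3. By part b) of that lemma, $8d|\Omega'|\le|\Omega|$. Hence it suffices to show that each piece $b$ satisfies

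$$I_R(b,f)^p\le CR^{C_0\eta}\,d\,|\Omega'|\,\kappa^{1-p/2}+CR^{-N},\tag{3.3}$$

where $C_0$ depends only on $p$.

Write $\mu=(w,s)\in\mathbb R^{n-1}\times\mathbb R$ and $F(z,y)=f(z,y)+sy$. In each of two cases we will find a number $0<\ell\le R$ and tame functions $b_{s,u}(z)$, $f_{s,u}(z)$, independent of $r$ and with $|b_{s,u}|\le C$, such that

$$\int b(z,y)e^{irF(z,y)}\,dy=\ell\int_{-2}^2b_{s,u}(z)e^{irf_{s,u}(z)}\,du\tag{3.4}$$

up to a negligible error, uniformly in $z$, $s$ and $r$. Minkowski's inequality then gives

$$I_R(b,f)^p\le C\ell^p\int_{-R}^R\int_{-2}^2I_R(b_{s,u},f_{s,u})^p\,du\,ds+CR^{-N},\tag{3.5}$$

where $I_R$ on the right is taken in $n-1$ variables.

**Case 1.** $Ad^2\ge R^{4\eta}$.

Here $A/2\le|F_{yy}|\le A$ on $Y_z$. Let $\Omega_s$ be the set of $z\in\Omega'$ for which $F_y(z,\cdot)$ has a zero $y_*(z)$ with $|y_*-c|\le2d$. This zero is the only one in $Y_z$, so it is a tame function of $z$.

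If $z\in\Omega'\setminus\Omega_s$, then $|F_y|\ge Ad/2$ on the support of $b$. Each integration by parts gains a factor $(Ad^2)^{-1}$, so the left side of (3.4) is negligible.

Now let $z\in\Omega_s$, and put $\ell=R^\eta A^{-1/2}\le d$. Let $\omega_0$ be a smooth function equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. On the support of $b\cdot(1-\omega_0((y-y_*)/\ell))$ we have

$$\ell\le|y-y_*|\le3d,\qquad|F_y|\ge A|y-y_*|/2.$$

By Lemma 2.3 b), each integration by parts there gains a factor $(A|y-y_*|^2)^{-1}\le R^{-2\eta}$. Thus (3.4) holds with

$$b_{s,u}(z)=1_{\Omega_s}(z)\,\omega_0(u)\,b(z,y_*+\ell u),\qquad f_{s,u}(z)=F(z,y_*+\ell u).$$

The phase $f_{s,u}$ differs from $\Phi(z)=F(z,y_*(z))$ by at most $2A\ell^2=2R^{2\eta}$. At almost every $z\in\Omega_s$ the implicit function theorem gives

$$\nabla^2\Phi=f_{zz}-\frac{f_{zy}f_{yz}}{f_{yy}},\qquad\text{so}\qquad|H_\Phi|=\frac{|H_f|}{|f_{yy}|}\ge\frac\kappa A,$$

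with the derivatives of $f$ evaluated at $(z,y_*)$. Lemma 2.1, applied with $h=\Phi-f_{s,u}$, yields

$$I_R(b_{s,u},f_{s,u})^p\le CR^{9p\eta}|\Omega_s|(\kappa/A)^{1-p/2}$$

up to a negligible error. For fixed $z$, the set of $s$ with $z\in\Omega_s$ is an interval of length at most $4Ad$. Therefore $\int|\Omega_s|\,ds\le4Ad|\Omega'|$. The main term in (3.5) is then at most

$$CR^{10p\eta}A^{-p/2}(\kappa/A)^{1-p/2}Ad\,|\Omega'|=CR^{10p\eta}d\,|\Omega'|\,\kappa^{1-p/2}.$$

This proves (3.3) in Case 1.

**Case 2.** $Ad^2<R^{4\eta}$.

For $z\in\Omega'$ define

$$\Phi(z)=F(z,c(z)),\qquad\sigma(z)=d\,F_y(z,c(z))=d\big(s+f_y(z,c(z))\big).$$

On the support of $b$ we have $|dF_y-\sigma|\le Ad^2$. If $|\sigma|>R^{5\eta}$, each integration by parts gains a factor $|\sigma|^{-1}$, and the left side of (3.4) is negligible. So (3.4) holds with $\ell=d$ and

$$b_{s,u}(z)=1_{\{|\sigma|\le R^{5\eta}\}}\,b(z,c+du),\qquad f_{s,u}(z)=F(z,c+du).$$

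Where $b_{s,u}\ne0$, both $\Phi$ and $\Phi+\sigma^2/2$ differ from $f_{s,u}$ by at most $R^{11\eta}$. We apply Lemma 2.1 with these two phases. Write

$$P_1(z,s)=H_\Phi(z),\qquad P_2(z,s)=H_{\Phi+\sigma^2/2}(z),\qquad s_0(z)=-f_y(z,c(z)).$$

Then (3.5) and Fubini's theorem show that $I_R(b,f)^p$ is bounded, up to a negligible error, by

$$CR^{33p\eta}d^p\int_{\Omega'}\int_{|s-s_0(z)|\le R^{5\eta}/d}\max(|P_1|,|P_2|)^{1-p/2}\,ds\,dz.\tag{3.6}$$

Fix an interior point $z$ of $\Omega'$ near which $c$ is $C^2$. Almost every point of $\Omega'$ is of this kind. The functions $\Phi$ and $\sigma$ are affine in $s$. Because $d$ is a constant, $\nabla\sigma$ and $\nabla^2\sigma$ do not depend on $s$. Since

$$\nabla^2(\sigma^2/2)=\nabla\sigma\otimes\nabla\sigma+\sigma\nabla^2\sigma,$$

both Hessian matrices are affine in $s$. Hence $P_1$ and $P_2$ are polynomials in $s$ of degree at most $n-1$.

Now take $s=s_0(z)$, so that $\sigma(z)=0$ and $F_y(z,c(z))=0$. The change of variables $y=c(z)+v$ has Jacobian $1$. Since $F_y=0$ at our point, the second derivatives of $c$ do not contribute to the Hessian of $F$ in the variables $(z,v)$. With $E=\nabla^2\Phi$ and $e=d^{-1}\nabla\sigma$, we obtain

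$$H_f(z,c(z))=\det\begin{pmatrix}E&e\\ e^T&f_{yy}\end{pmatrix}=f_{yy}\det E-e^T\operatorname{adj}(E)\,e.$$

On the other hand, $P_1=\det E$ and

$$P_2=\det(E+d^2ee^T)=\det E+d^2e^T\operatorname{adj}(E)\,e.$$

Eliminating the adjugate gives

$$d^2H_f(z,c(z))=(1+d^2f_{yy})P_1(z,s_0)-P_2(z,s_0).\tag{3.7}$$

For $n=1$ this holds trivially, with $P_1=P_2=1$.

By (3.7), one of the two polynomials has absolute value at least $d^2\kappa/(2+R^{4\eta})$ at $s_0$. In view of (3.2), Lemma 2.2 applies to that polynomial with $\gamma=p/2-1$. The inner integral in (3.6) is therefore at most

$$CR^{(2p+1)\eta}d^{-1}(d^2\kappa)^{1-p/2}.$$

Thus (3.6) is at most $CR^{C_0\eta}d\,|\Omega'|\,\kappa^{1-p/2}$. This proves (3.3) in Case 2, and with it (1.4).

It remains to show that the range of $p$ is sharp. For small $\delta$, let

$$u=(|x|^2-1)/\delta,\qquad a=1_{\{1\le u\le2\}},\qquad f=u^2/16,\qquad R=1/\delta.$$

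For $|\mu|\le1/8$ the phase in (1.3) has absolute value at most $1$ on the support of $a$. Hence $I_R(a,f)\ge c\delta$. On the same set $H_f$ is comparable to $\delta^{-(n+1)}$. So (1.4) for all $\epsilon$ and $N$ forces $p\ge1+(n+1)(p/2-1)$, which is the same as $(n-1)p\le2n$. This completes the proof of Theorem 1.1. ∎

## 4. Proofs of Theorems 1.2–1.5

Constants may now also depend on $S$ and $\phi$. We write $T_b$ for (1.1) with $\phi$ replaced by $b$. For a symmetric matrix $E$ with eigenvalues $\nu_j$, let $\Delta(E)=\prod(1+|\nu_j|)$.

**Lemma 4.1.** Let $p$ be admissible. Let $a$ and $f$ be tame, with $|a|\le1$ and $f$ real-valued. Let $G:\mathbb R\to[0,1]$ be tame, with $|G(t)-G(t')|\le R|t-t'|^{1/(2n+2)}$. Put $b=a\,\phi\,G(H)$. Then for $|\lambda|\le R$,

$$I_R(b,\lambda S+f)^p\le CR^\epsilon\int|b|^p\,\Delta(\lambda\nabla^2S+\nabla^2f)^{1-p/2}\,dx+CR^{-N}.\tag{4.1}$$

**Proof.** Cover the support of $\phi$ by $O(R^{n\eta})$ disjoint cubes of side $R^{-\eta}$, where $\eta$ is small. On each cube, replace $S$ and $\phi$ by Taylor polynomials of a fixed degree, so large that the errors are negligible in $C^2$. Replace $H$ by the Hessian determinant of the polynomial.

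The amplitude and phase change by negligible amounts. The quantity $\Delta$, which is at least $1$, changes by a bounded factor. The new amplitude and phase are tame.

Apply Lemma 2.1 in dimension $n$, with $h_j=j|x|^2/2$ for $j=0,\dots,n$. Given $n$ eigenvalues $\nu_i$, one of these $n+1$ values of $j$ satisfies $|\nu_i+j|\ge1/2$ for every $i$. For that $j$ we have $|\det(E+jI)|\ge c\,\Delta(E)$. Summing over the cubes gives (4.1). ∎

**Proof of Theorem 1.2.** Use Lemma 4.1 with $a=G=1$, $f=0$, and $R$ a large constant times $\lambda$. Outside $[-R,R]^n$, integration by parts gives $|T(\lambda,\mu)|\le C_M|\mu|^{-M}$ for every $M$. ∎

**Proof of Theorem 1.5.** The exponent $p_0$ is admissible, and $1-p_0/2=-1/n$. Also $\Delta(E)\ge\max(1,|\det E|)$.

If $H(x)\neq0$, then $\det(\lambda\nabla^2S+\nabla^2f)$ is a polynomial in $\lambda$ of degree $n$ with leading coefficient $H(x)$. Denote its roots by $\lambda_j$. Then

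$$\Delta(\lambda\nabla^2S+\nabla^2f)^{-1/n}\le\sum_{j=1}^n\min\big(1,\ |H|^{-1/n}|\lambda-\lambda_j|^{-1}\big).$$

The integral of the left side over $|\lambda|\le R$ is at most $C(\log R)(|H|+R^{-n})^{-1/n}$. When $|H|\le R^{-n}$ this follows simply from $\Delta\ge1$. Integrating (4.1) in $\lambda$, we get

$$\int_{[-R,R]^{n+1}}|T_{be^{if}}|^{p_0}\le CR^\epsilon\int|b|^{p_0}(|H|+R^{-n})^{-1/n}\,dx+CR^{-N}.\tag{4.2}$$

To obtain (1.6), take $G=1$ and $\phi=1$ on $Q_0$, and normalize so that $\|a\|_{p_0}=1$. The right side of (1.6) is then bounded below. The part of $a$ where $|a|>R^M$ has $L^1$ norm at most $R^{-M(p_0-1)}$, so it is negligible. Apply (4.2) to $R^{-M}$ times the remaining part, with $N$ large. ∎

The other two theorems need two more lemmas. The first is ordinary stationary phase, with the dependence on the curvature recorded.

**Lemma 4.2.** There are $k$ and $\eta_0>0$, depending only on $n$, such that the following holds. Let $\lambda\ge1$ and $\lambda^{-\eta_0}\le\kappa\le1$. Let $b$ be supported in $\{x\in\operatorname{supp}\phi:|H(x)|\ge\kappa\}$, with $|\partial^\alpha b|\le C\kappa^{-|\alpha|}$ for $|\alpha|\le k$. Then

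$$\lambda^{n/2}|T_b(\lambda,-\lambda v)|\le C+C\sum_{\nabla S(x)=v}|b(x)|\,|H(x)|^{-1/2}.$$

The sum has $O(\kappa^{-2n})$ nonzero terms.

**Proof.** Take a partition of unity on $O(\kappa^{-2n})$ balls of radius $c\kappa^2$. Near the support of $b$ we have $\|(\nabla^2S)^{-1}\|\le C/\kappa$. By the inverse function theorem, each ball falls into one of two cases.

In the first case $|\nabla S-v|\ge c\kappa^3$ on the ball. Integration by parts then gives an error $O(\lambda^{-n})$ if $\eta_0$ is small.

In the second case there is a unique nearby point $x_0$ with $\nabla S(x_0)=v$, and $|\nabla S(x)-v|\ge c\kappa|x-x_0|$ on the ball. Let $\delta=1/(4n+12)$. Integration by parts confines the integral smoothly to $|x-x_0|\le\lambda^{-1/2+\delta}$, again with error $O(\lambda^{-n})$. There we replace the phase by its quadratic Taylor polynomial and the amplitude by its value at $x_0$. This costs $O(\kappa^{-2}\lambda^{-n/2-1/4})$. The remaining cut-off Gaussian integral has modulus $(2\pi/\lambda)^{n/2}|H(x_0)|^{-1/2}+O(\lambda^{-n})$.

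For small $\eta_0$, the errors from all the balls add up to $O(\lambda^{-n/2})$. ∎

The second lemma supplies all the lower bounds.

**Lemma 4.3.** Let $b$ be Hölder continuous of order $\theta\in(0,1]$, with compact support in $U$. Put

$$\rho_\lambda(v)=(\lambda/2\pi)^n|T_b(\lambda,-\lambda v)|^2.$$

Then for $\chi\in C_c^\infty(\mathbb R^n)$ and $\lambda\ge1$,

$$\Big|\int\chi\rho_\lambda\,dv-\int\chi(\nabla S)|b|^2\,dx\Big|\le C\lambda^{-\theta}\int(1+|w|^2)|\hat\chi(w)|\,dw.$$

**Proof.** We may assume $S\in C_c^\infty(\mathbb R^n)$. Expanding the square shows that

$$\int\chi\rho_\lambda=(2\pi)^{-n}\iint b(x)\overline{b(x-w/\lambda)}\,e^{i\lambda(S(x)-S(x-w/\lambda))}\hat\chi(w)\,dw\,dx.$$

Replace $b(x-w/\lambda)$ by $b(x)$, and the exponential by $e^{iw\cdot\nabla S(x)}$. This produces the stated error, and Fourier inversion gives the main term. ∎

We will use Lemma 4.3 together with the identity

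$$\|\rho_\lambda\|_{p/2}^{p/2}=c_{n,p}\,\lambda^{n(p/2-1)}\|T_b(\lambda,\cdot)\|_p^p.\tag{4.3}$$

Taking $\chi=1$ on $\nabla S(\operatorname{supp}b)$ and using Hölder's inequality, we find that for every nonzero $b$, every $p\ge2$ and all large $\lambda$,

$$\|T_b(\lambda,\cdot)\|_p\ge c\lambda^{-n(1/2-1/p)}.\tag{4.4}$$

In particular, $T_b\notin L^{p_0}(\mathbb R^{n+1})$.

**Proof of Theorem 1.3.** That c) implies b) is a change of variables.

Assume b). By (4.3), the functions $\rho_\lambda$ for $b=\phi$ are bounded in $L^{p/2}$. By Lemma 4.3, the image of the measure $|\phi|^2dx$ under $\nabla S$ therefore has a density $\rho\in L^{p/2}$. Sard's theorem then shows that $H\ne0$ almost everywhere on $\{\phi\ne0\}$. Consequently

$$\rho(v)=\sum_{\nabla S(x)=v}|\phi(x)|^2|H(x)|^{-1}$$

for almost every $v$. Since $p/2\ge1$,

$$\int|\phi|^p|H|^{1-p/2}\,dx=\int\sum_{\nabla S(x)=v}\big(|\phi|^2|H|^{-1}\big)^{p/2}\,dv\le\int\rho^{p/2}\,dv<\infty.$$

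This proves a).

Assume a). We use two standard consequences of analyticity; see [BM]. By resolution of singularities, $|H|^{1-p/2-\delta}$ is integrable on $\operatorname{supp}\phi$ for some $\delta>0$. By Gabrielov's theorem, the number of solutions of $\nabla S(x)=v$ with $x\in\operatorname{supp}\phi$ and $H(x)\ne0$ is bounded independently of $v$. Let $W(v)$ be the sum of $|H(x)|^{-1/2}$ over these solutions. Then

$$\int W^p\,dv\le C\int_{\operatorname{supp}\phi}|H|^{1-p/2}\,dx<\infty.$$

For large $|v|$, integration by parts shows that $T^*(v)$ decays rapidly. So we only consider $v$ in a fixed ball $V$.

Let $\Lambda\ge1$ be dyadic and let $\Lambda\le\lambda\le2\Lambda$. Put $\kappa=\Lambda^{-\eta_0}$ and $G(t)=1-\psi(|t|/\kappa)$, where $\psi$ is the $C^k$ function from Section 2. Write $\phi=b_1+b_2$, with $b_1=\phi G(H)$. By Lemma 4.2,

$$\lambda^{n/2}|T_{b_2}(\lambda,-\lambda v)|\le C(1+W(v)),$$

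uniformly in $\Lambda$. For $b_1$ we use Lemma 4.1, with phase $\Lambda S$ and $R=C\Lambda$. This gives

$$\int_V\sup_{\Lambda\le\lambda\le2\Lambda}\lambda^{np/2}|T_{b_1}(\lambda,-\lambda v)|^p\,dv\le C\Lambda^\epsilon\int_{|H|\le2\kappa}|\phi|^p|H|^{1-p/2}\,dx+C\Lambda^{-1}.$$

The right side is at most $C\Lambda^{\epsilon-\eta_0\delta}+C\Lambda^{-1}$. Choosing $\epsilon<\eta_0\delta$ and summing over $\Lambda$ proves c). ∎

**An example.** Let $n\ge5$. Write $x=(x',\zeta)\in\mathbb R^{n-2}\times\mathbb R^2$ and $u=|x'|-1$. On the set where $|u|<1/2$ and $|\zeta|<1/2$, let

$$S=u^3/3+(1+u)|\zeta|^2.$$

Then

$$H=8(1+u)^{4-n}(u^2+|\zeta|^2)^{n-3}\big(u(1+u)-|\zeta|^2\big).$$

Using the last factor as a coordinate in place of $u$, we see that $|H|^{-\gamma}$ is locally integrable for $\gamma<3/(2n-5)$.

Let $\phi=\phi_1(u)\phi_2(\zeta)$, with both factors equal to $1$ near $0$. Take $\mu=(\mu',\mu'')$ with $|\mu'|\le1$ and $|\mu''|\le\lambda^{2/3}$. Up to $O(\lambda^{-M})$, the $\zeta$-integral equals

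$$\frac{i\pi}{\lambda(1+u)}\,e^{-i|\mu''|^2/(4\lambda(1+u))}.$$

Substitute $u=\lambda^{-1/3}w$ and control the tails by van der Corput's lemma. Uniformly in such $\mu$, we get

$$\lambda^{4/3}|T(\lambda,\mu)|=2\pi^2\operatorname{Ai}\Big(\frac{|\mu''|^2}{4\lambda^{4/3}}\Big)\Big|\int_{S^{n-3}}e^{i\mu'\cdot\omega}\,d\omega\Big|+o(1).$$

The right side is bounded below, so $\|T(\lambda,\cdot)\|_p^p\ge c\lambda^{-4(p-1)/3}$. Hence a) of Theorem 1.3 holds and b) fails whenever

$$\frac4{3n-8}<\frac p2-1<\frac3{2n-5}.$$

This interval is nonempty for $n\ge5$.

**Proof of Theorem 1.4.** Let $b=\phi|H|^\alpha$, where $\alpha=0$ in part a) and $\alpha=1/(2n+2)$ in part b).

We first prove the positive statements. In both cases (4.2) gives

$$\int_{[-R,R]^{n+1}}|T_b|^{p_0}\le C_\epsilon R^\epsilon\qquad\text{for every }\epsilon>0.\tag{4.5}$$

In part a) this follows from $(|H|+R^{-n})^{-1/n}\le R^{1-n\gamma}|H|^{-\gamma}$, with $\gamma$ close to $1/n$. In part b) it follows from $|b|^{p_0}\le C|H|^{1/n}$.

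Next, $T_b$ has some power decay. Let $R=|(\lambda,\mu)|$ and $\kappa=R^{-\eta}$ with $\eta$ small. Split $b$ by a smooth cutoff at $|H|\sim\kappa$. In both cases the part where $|H|\le2\kappa$ has $L^1$ norm $O(\kappa^c)$ for some $c>0$. The other part contributes $O(R^{-1/2}\kappa^{-C})$, by Lemma 4.2 if $|\lambda|$ is comparable to $R$ and by integration by parts otherwise. Thus $|T_b|\le CR^{-\beta}$ for some $\beta>0$. Combining this with (4.5) and summing over dyadic shells gives $T_b\in L^p$ for every $p>p_0$.

For the converse statements, let $0\le\alpha\le1$ and suppose that $T_b\in L^p$ for every $p>p_0$. Let $\phi=1$ near a compact set $Q_0$. For small $\kappa$, let $E$ be a nonempty union of grid cubes of side $c\kappa$, each meeting $Q_0$, such that $|H|\le2\kappa$ and $|b|\ge c\kappa^\alpha$ on $E$.

On each cube, $\nabla S$ is affine up to $O(\kappa^2)$. The $\kappa^2$-neighborhood of the image of the cube therefore has measure at most

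$$C\prod_j(\kappa|k_j|+\kappa^2)\le C\kappa^{n+1}.$$

So there is a function $0\le\chi\le1$, equal to $1$ on $\nabla S(E)$, with support of measure at most $C\kappa|E|$ and with derivatives of order $j$ bounded by $C_j\kappa^{-2j}$.

If $\lambda\ge\kappa^{-C_1}$ with $C_1$ large, Lemma 4.3 gives $\int\chi\rho_\lambda\ge c\kappa^{2\alpha}|E|$. Hölder's inequality and (4.3) then yield

$$\|T_b(\lambda,\cdot)\|_p^p\ge c\lambda^{-n(p/2-1)}\kappa^{\alpha p+1-p/2}|E|.$$

Integrate over $\kappa^{-C_1}\le\lambda\le2\kappa^{-C_1}$ and take $p$ close to $p_0$. For every $\delta>0$ we obtain

$$|E|\le C_\delta\,\kappa^{1/n-\alpha p_0-\delta}.\tag{4.6}$$

When $\alpha=0$, we can choose $E$ to contain $\{x\in Q_0:|H|\le\kappa\}$. Then (4.6) shows that $|H|^{-\gamma}$ is integrable on $Q_0$ for every $\gamma<1/n$. This completes part a).

When $\alpha<1/(2n+2)$, take $S=x_1^{m+2}+x_2^2+\dots+x_n^2$ and $Q_0=[-1,1]^n$. Choose $E$ to cover $\{x\in Q_0:\kappa/2\le|H|\le\kappa\}$. Then $|E|\ge c\kappa^{1/m}$, which contradicts (4.6) for large $m$. This completes part b). ∎

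## 5. Proof of the PDE Theorem

**Proof of Theorem 1.6.** Choose $\phi$ equal to $1$ on $B$ and supported where $|H|^{1-q_0/2}$ is integrable. The solution of (1.7) is

$$u(t,\cdot)=(2\pi)^{-n}\,g*T(t,\cdot).$$

By Plancherel's theorem, this convolution operator is bounded from $L^2$ to $L^2$ and from $L^1$ to $L^2$, uniformly in $t$. Apply Theorem 1.3 to $S$ and to $-S$. It shows that the norm from $L^1$ to $L^{q_0}$ is at most $C(1+|t|)^{-n(1/2-1/q_0)}$. The Riesz–Thorin theorem now gives (1.8) on the stated triangle.

We also have $u(t,\cdot)=(2\pi)^{-n}T_{\hat g}(t,\cdot)$. By (4.4), no nonzero solution decays faster than the rate in (1.8).

Finally, suppose that (1.8) holds for $(p,q)=(1,q_0)$. Then b) of Theorem 1.3 holds on $B$ with exponent $q_0$. Hence $|H|^{1-q_0/2}$ is locally integrable on $B$. ∎
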